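\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Question}[equation]{Question}
\newcommand{\bG}{\mathbf G}
\newcommand{\bB}{\mathbf B}
\newcommand{\bb}{\mathbf b}
\newcommand{\bw}{\mathbf w}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fM}{\mathfrak M}
\newcommand{\WT}{W_{\mathcal T}}
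\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\hN}{\operatorname{ht}_N}
\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\Inv}{\operatorname{Inv}}

\begin{document}

\title[Transverse slices in the double-affine flag variety]{Transverse slices in the double-affine flag variety: resolutions and rational singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\bG$ be a formal Kac-Moody group of untwisted affine type, and let $y\le x$ be elements of positive level in the double-affine Bruhat order. We realize the transverse slice attached to $(y,x)$ as a dense constructible subset of a normal affine cone of dimension $\ell(x)-\ell(y)$, which depends on an auxiliary large integer. We construct a modular resolution of this cone and prove that the cone is Cohen-Macaulay with rational singularities. The open stratum of the slice is identified with a moduli space of parabolic bundles on a surface.
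\end{abstract}

\maketitle

\section{Introduction}

\subsection{Transverse slices and previous work}

Let $\bG$ be an untwisted affine Kac-Moody group, let $F=\CC((\pi))$, and let $I,I_\infty\subset\bG(F)$ be opposite Iwahori subgroups. Following Braverman, Kazhdan, and Patnaik \cite{BKP}, one regards the $I$-orbits indexed by the semigroup $\WT=\mathcal T\rtimes W$ as the Schubert cells of a double-affine flag variety. The semigroup $\WT$ has a Bruhat order \cite{BKP,M1}. Muthiah and Orr \cite{MO} proved that a $\ZZ$-valued length function $\ell$ is strictly compatible with this order, and Philippe \cite{Ph} proved that $\ell$ is a grading.

The cells have infinite dimension and infinite codimension, so one studies their transverse slices. Put
\begin{equation}
X_y^x=(IxI\cap I_\infty yI)/I,\qquad \overline X{}_y^{\,x}=\bigsqcup_{z\le x}X_y^z .
\end{equation}
In \cite[Section 8]{MO}, Muthiah and Orr ask for an affine scheme of finite type and of dimension $\ell(x)-\ell(y)$ that models the slice $\overline X{}_y^{\,x}$. They also ask for a description of $X_y^x$ by bundles on a surface.

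Most later work on these sets concerns point counts. Muthiah \cite{M2} and H\'ebert and Philippe \cite{HP2} define $R$-polynomials by path models, and Patnaik \cite{Pa} proves a finiteness theorem for a completed group. See \cite{DLM} for a bar operation on the Hecke algebra. For the Grassmannian, Braverman and Finkelberg \cite{BF1} propose Uhlenbeck spaces as a definition of the slices, and Bouthier and Vasserot \cite{BV} develop a theory of sheaves. We know of no earlier result on the singularities of the Iwahori slices.

\subsection{Resolutions and rational singularities}

Ordinary Schubert varieties have Bott-Samelson resolutions, are Cohen-Macaulay, and have rational singularities. We prove a double-affine version of these statements. Throughout, $\bG$ is the \emph{formal} loop group of a simple simply connected group $G_0$.

\begin{Theorem}\label{thm:main}
Let $y\le x$ be elements of $\WT$ of positive level. The set $Z=\{z\le x\mid X_y^z\ne\varnothing\}$ is finite and contains $[y,x]$. For every sufficiently large integer $N$ there are normal irreducible affine varieties $S_y^z$, $z\in Z$, with the following properties.
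\begin{enumerate}[(1)]
\item $S_y^z$ has dimension $\ell(z)-\ell(y)$ and is contracted to a point by an action of $\Gm$.
\item There is an explicit bijection from $X_y^z$ to a smooth dense open subset $M_y^z\subset S_y^z$. This subset is a moduli space of framed parabolic $G_0$-bundles on $\PP^1\times\PP^1$, equivariant under a cyclic group.
\item For $z'\le z$ in $Z$ there are finite morphisms $S_y^{z'}\to S_y^z$, compatible with composition. They induce an injection $\overline X{}_y^{\,x}\hookrightarrow S_y^x$, under which each $X_y^z$ is locally closed.
\item There is a proper morphism $Y_y^x\to S_y^x$ from a smooth Deligne-Mumford stack of stable maps. It is an isomorphism over $M_y^x$, and $Y_y^x\smallsetminus M_y^x$ is a normal crossings divisor.
\item There is an effective $\QQ$-divisor $\Theta$ such that $(S_y^x,\Theta)$ is Kawamata log terminal. In particular, $S_y^x$ is Cohen-Macaulay and has rational singularities.
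\item If $\partial$ is the reduced divisorial part of $S_y^x\smallsetminus M_y^x$, then $K_{S_y^x}+\partial\sim_\QQ0$ and $(S_y^x,\partial)$ is log canonical.
\end{enumerate}
\end{Theorem}

There is no restriction on the type of $G_0$. At level zero the intervals are ordinary Bruhat intervals in $W$.

\subsection{The method}

Let $t$ be the loop variable of $\bG$. The starting point is the change of variables
\[
(t,\pi)\longmapsto(t,b),\qquad b=t^N/\pi .
\]
It mixes the two loops, as does the $SL_2(\ZZ)$-symmetry of the double affine Hecke algebra \cite{Ch}. For large $N$ it turns a point of $X_y^x$ into a rational curve, with parameter $b$, in Kashiwara's thick flag scheme. The Iwahori conditions become an orbifold structure on this curve at $0$ and $\infty$ (Theorem \ref{thm:cosets}). We then let the curve degenerate, compute the canonical class of the resulting stack, and read off the singularities (Theorem \ref{thm:klt}). The dimension is computed at a torus-invariant curve, where the tangent space is counted by the inversion set $\Inv^{++}$ of \cite{MO}.

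The idea of computing discrepancies on a space of stable maps is due to Braverman and Finkelberg \cite{BF2}. They prove that zastava spaces have rational singularities in simply-laced finite type and in affine type A, and in \cite{BF3} they treat a twisted version using fixed loci. S.~Kato \cite{Ka} imposes Schubert conditions in finite type. The perturbation of an anticanonical boundary is modeled on \cite{AS,KS}, and our proof of irreducibility uses the factorization technique of \cite{BFG}.

\subsection{Some remarks on the scope of the theorem}

The set $\overline X{}_y^{\,x}$ does not depend on $N$, but we do not claim that $S_y^x$ is independent of $N$. Nor do we claim that the slice fills $S_y^x$. As with Uhlenbeck spaces, the cone may contain further limit points. Thus we answer the first question of \cite{MO} by adding a boundary to the slice. We do not prove that $Z=[y,x]$, and we make no claim for the polynomial loop group or in positive characteristic.

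\section{Notation}

\subsection{Groups}

Let $T_0\subset B_0\subset G_0$ be a maximal torus and a Borel subgroup, and let $h$ be the Coxeter number. Fix a faithful self-dual representation $V$ of $G_0$. Write $Q$, $Q^\vee$, $W$ for the affine root lattice, coroot lattice, and Weyl group. Let $\delta\in Q$ be the minimal imaginary root, $c\in Q^\vee$ the canonical central element, $\Lambda_i$ the fundamental weights, and $\rho=\sum\Lambda_i$. Heights are denoted by $\hgt\beta$ on $Q$ and by $|d|$ on $Q^\vee$.

Let $\cO=\CC[[\pi]]$. For $R=F,\cO,\CC[\pi^{-1}]$, the group $\bG(R)$ is the standard central extension of $G_0(R((t)))$ by $R^\times$, extended by loop rotation. Let $\bB$ be its Borel subgroup of power series in $t$, and $\bB_-$ the opposite Borel subgroup of polynomials in $t^{-1}$. Then $I\subset\bG(\cO)$ and $I_\infty\subset\bG(\CC[\pi^{-1}])$ are the preimages of $\bB$ and $\bB_-$ under reduction modulo $\pi$ and $\pi^{-1}$.

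\subsection{Double-affine roots}

By a \emph{root} we mean a nonzero weight $\alpha+j\delta+n\pi\in Q\oplus\ZZ\pi$ of $\mathfrak g_0[t^{\pm1},\pi^{\pm1}]$. It is real if $\alpha\neq0$. For $\beta\in Q$ we write $\beta+n\pi\ge0$ if $(n,\hgt\beta)\ge(0,0)$ lexicographically. An element $\pi^\mu w\in\WT$ has level $\langle\mu,\delta\rangle$ and acts by
\[
\pi^\mu w(\beta+n\pi)=w\beta+(n+\langle\mu,w\beta\rangle)\pi .
\]
A real root $\gamma=\beta+n\pi$ has the reflection $s_\gamma=\pi^{n\beta^\vee}s_\beta$. The Bruhat order is generated by the relations $z<zs_\gamma$, where $\gamma>0$ and $z\gamma>0$. In this situation \cite[Theorem 3.7]{MO} states that
\begin{equation}\label{eq:MO}
\ell(zs_\gamma)-\ell(z)=\#\Inv^{++}_z(s_\gamma),\qquad
\Inv^{++}_z(s_\gamma)=\{\eta\mid \eta,\ -s_\gamma\eta,\ z\eta,\ -zs_\gamma\eta\text{ are all}>0\}.
\end{equation}
We also use that an element of positive level covers only finitely many elements \cite{HP1}.

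\subsection{The thick flag scheme}

Let $\bG^-$ be the central extension of $G_0((t^{-1}))$. Let $T\subset\bG^-$ be the torus with cocharacter lattice $Q^\vee$, and let $B=TU$ be the Borel subgroup of polynomials in $t$. Let $U^-$ be the pro-unipotent group of all negative roots. Kashiwara's flag scheme $\fB=\bG^-/B$ \cite{Kas} is covered by the charts $wU^-B/B$, on which we use exponential coordinates. It parametrizes $G_0$-bundles on $\PP^1_t$ with a $B_0$-reduction at $0$ and a formal trivialization at $\infty$. The torus $T_{\rm ad}=\operatorname{Hom}(Q,\Gm)$ acts on $\bG^-$ and on $\fB$.

A curve in $\fB$ has a degree $d\in Q^\vee$, defined by the line bundles $\cO(\Lambda_i)$. Based maps $\PP^1\to\fB$ of degree $d$ form a smooth scheme of dimension $2|d|$ \cite{BFG}.

\section{Equivariant curves in the thick flag scheme}

\subsection{The moduli spaces}

Fix $m\ge2$ and a homomorphism $\sigma:\mu_m\to T_{\rm ad}$ on which no real root is trivial. Put $A=(U^-)^\sigma$. This group involves only imaginary roots, so it is normalized by $W$. Inspecting the charts gives $\fB^\sigma=\bigsqcup_{w\in W}AwB/B$.

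A \emph{label} is a pair $a=(w_a,d_a)\in W\times Q^\vee$. Let $M_a^{a'}$ be the space of maps $\varphi:\PP^1_u\to\fB$ of degree $d_{a'}-d_a$ such that
\begin{equation}\label{eq:M}
\varphi(\zeta u)=\sigma(\zeta)\varphi(u)\quad(\zeta\in\mu_m),\qquad
\varphi(\infty)=w_aB,\qquad \varphi(0)\in Aw_{a'}B/B .
\end{equation}
Let $Y_a^{a'}$ be the stack of stable maps $(\pr,\varphi):(C,0)\to\PP^1_u\times\fB$ of genus zero and degree $(1,d_{a'}-d_a)$, together with an action of $\mu_m$ on $(C,0)$, such that:
\begin{itemize}
\item $\pr(0)=0$, and $\pr$ is an isomorphism over a neighborhood of $\infty$;
\item $\pr$ and $\varphi$ are equivariant, and the last two conditions of \eqref{eq:M} hold;
\item the action is balanced, that is, the stabilizer of each node acts on its two branches by inverse characters.
\end{itemize}
The component on which $\pr$ has degree one is the \emph{main component}. The group $\mu_m$ acts faithfully on each component of the chain joining $\infty$ to $0$, so it permutes the remaining trees freely.

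We abbreviate these spaces to $M\subset Y$ and assume that $Y$ is nonempty. After translating by $w_a^{-1}$ and conjugating $\sigma$, we may assume that $w_a=1$.

\subsection{Smoothness and properness}

Let $C$ be a family of nodal curves of genus zero with a section $\infty$. Since $R\Gamma(C,\cO(-\infty))=0$, a map $\varphi:C\to\fB$ with $\varphi(\infty)=B$ is equivalent to the following data: a $G_0$-bundle $E$ on $C\times\PP^1_t$ that is trivial on $C\times\{\infty\}$, a $B_0$-reduction along $C\times\{0\}$, and a compatible trivialization along $\{\infty\}\times\PP^1_t$. In particular, $M$ is a moduli space of equivariant framed parabolic bundles on $\PP^1\times\PP^1$.

The complex $R\Gamma(C,E_V(-\infty))$ on $\PP^1_t$ is perfect, and it is acyclic near $t=\infty$. Its determinant is a monic polynomial $\vartheta(t)$, the \emph{jumping polynomial}, whose degree $e$ depends only on the degree of $\varphi$. Filtering $\cO_C(-\infty)$ by components shows that $\vartheta$ is the product of the jumping polynomials of the components.

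The polynomial $\vartheta$ annihilates $H^1(C,E_V(-\infty))$. So for $v\in V$ the section $\vartheta v$ extends uniquely from $\{\infty\}\times\Aff^1$ to $C\times\Aff^1$. The same holds for the dual bundle. Hence:
\begin{equation}\label{eq:poles}
\parbox{0.85\textwidth}{the formal trivialization of $E$ at $t=\infty$ extends to the locus $\vartheta\ne0$, and on $V$ both it and its inverse have poles bounded by $\vartheta$.}
\end{equation}
Let $\cZ\subset\fB\times\Aff^e$ be the scheme of pairs consisting of a point of $\fB$ and a monic polynomial $\vartheta$ for which \eqref{eq:poles} holds. It is a bounded closed part of a Beilinson-Drinfeld flag variety, so it is projective over $\Aff^e$. If $\vartheta$ has $r$ distinct nonzero roots, the reduced fiber lies in $\mathrm{Fl}\times\mathrm{Gr}^r$, where $\mathrm{Fl}$ and $\mathrm{Gr}$ are the usual affine flag variety and Grassmannian of $G_0$. Each $\cO(\Lambda_i)$ is nef on $\mathrm{Fl}$ and ample on each factor $\mathrm{Gr}$, and $\cO(\rho)$ is ample.

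\begin{Proposition}\label{prop:Y}
$Y$ is a smooth Deligne-Mumford stack, and $Y\smallsetminus M$ is a normal crossings divisor. There is a proper morphism from $Y$ to an affine space $\Aff$. The image of a point determines, and is determined by, the polynomial $\vartheta$, the main component, and the $\cO(\rho)$-degree of the tree over each $u\in\Aff^1$.
\end{Proposition}

\begin{proof}
Embed $\cZ$ equivariantly in $\PP^n\times\Aff^e$ by a power of $\cO(\rho)$, and represent the section $B$ by a homogeneous unimodular vector $v(\vartheta)$. Stable maps to $\PP^1\times\PP^n$ form a proper stack. By Givental's main lemma \cite{Gi}, this stack has a morphism to the projective space of polynomial vectors in $u$. The morphism multiplies the vector of the main component by a power of $u-u_0$ for each tree over a point $u_0$, with exponent the degree of the tree.

Our conditions at $\infty$ say exactly that the leading coefficient of this vector can be normalized to $v(\vartheta)$. The other coefficients, together with those of $\vartheta$, are the coordinates of $\Aff$. It is a closed condition that the map lands in $\cZ$ and has jumping polynomial $\vartheta$. So based stable maps to $\fB$ form a stack that is proper over $\Aff$. The choice of a $\mu_m$-action is a finite morphism, and the remaining conditions are open and closed. This gives the proper map $Y\to\Aff$.

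Let $\fM$ be the stack of curves $(C,0,\pr)$ with a balanced action. It is smooth, and its boundary has normal crossings, with one smoothing parameter for each orbit of nodes. Let $\fa\subset\operatorname{ad}E$ be the sheaf of sections that preserve the $B_0$-reduction. For fixed $C$, deformations of $\varphi$ are governed by $R\Gamma(C\times\PP^1,\fa(-\infty))[1]$, where $\infty$ denotes the divisor $\{\infty\}\times\PP^1$. The bundle $\fa$ is trivial on the general curve $C\times\{t\}$. Since $\cO_C(-\infty)$ and $\omega_C(\infty)$ have no sections, $H^0$ vanishes, and $H^2$ vanishes by Serre duality. Taking $\mu_m$-invariants, we see that $Y\to\fM$ is smooth, with relative tangent space $H^1(\fa(-\infty))^{\mu_m}$.
\end{proof}

\subsection{Irreducibility}

\begin{Proposition}\label{prop:irr}
$M$, and hence $Y$, is irreducible.
\end{Proposition}

\begin{proof}
Let $p_i$ be the highest weight section of $\cO(\Lambda_i)$. The big cell $U^-$ is the locus where no $p_i$ vanishes. A point where only $p_i$ vanishes lies in the chart of $s_i$, and there $p_i$ is a linear coordinate. All other Birkhoff cells have codimension at least two, so the divisor of $\prod p_i$ is reduced. For $\varphi\in M$, let $q_i(u)$ be the monic equation of $\varphi^*p_i$.

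We first explain how to build a family of curves from local data. Let $q_i\in R[u]$ be monic, put $q=u\prod q_i$, and let $\widehat R$ be the $q$-adic completion of $R[u]$. Let $\psi:\Spec\widehat R\to\fB$ be an equivariant map such that $\psi^*p_i$ generates $(q_i)$. The module $\widehat R[1/q]$ is the direct sum of $\widehat R$ and the module of proper fractions with denominator a power of $q$. By induction on height there is therefore a unique factorization
\[
\psi=g\varphi\quad\text{in }U^-(\widehat R[1/q]),
\]
where $g\in U^-(\widehat R)$ and the coordinates of $\varphi$ are proper fractions. Since $\varphi=g^{-1}\psi$, the map $\varphi$ extends across $q=0$, and so it is a based map $\PP^1_R\to\fB$. By uniqueness $\varphi$ and $g$ are equivariant, so $\varphi(0)\in A\psi(0)$. If $\psi$ is the restriction of a based map, we recover that map.

Equivariant arcs at $u=0$ in the chart of $w_{a'}$ form a vector space. Let $n_i$ be the minimal order of vanishing of $p_i$ on these arcs. Call $\varphi\in M$ \emph{generic} if each $q_i$ has order $n_i$ at $0$ and all nonzero roots of $\prod q_i$ are simple.

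Every component of $M$ contains a generic point. Indeed, start from any $\varphi$, and move its arc at $0$, over $\CC[[\lambda]]$, along a line towards an arc with orders $n_i$. Weierstrass preparation supplies the $q_i$, and the construction above gives a deformation of $\varphi$ with the minimal orders at $0$. Next, at one point $u_0$ in each orbit of nonzero roots, translate the arc by a formal vector $(\lambda_1,\dots,\lambda_r)$ in the finitely many coordinates on which $\prod p_i$ depends. The pullback of the divisor of $\prod p_i$ to $\CC[[\lambda_1,\dots,\lambda_r,u-u_0]]$ is reduced and finite over $\CC[[\lambda_1,\dots,\lambda_r]]$. It is therefore generically \'etale, and the roots become simple.

Finally, any two generic points have the same number of orbits of nonzero roots of each $q_i$. Match these orbits, and interpolate linearly between the roots, between the arcs at the roots (in the charts of the $s_i$), and between the arcs at $0$. Over an open subset of $\Aff^1$ containing $0$ and $1$, the local data remain generic. The construction gives an irreducible curve in $M$ through the two points. Since $M$ is smooth, it is irreducible.
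\end{proof}

\subsection{The cone}

Define
\begin{equation}
S_a^{a'}=S=\Spec\Gamma(Y,\cO_Y).
\end{equation}
By Propositions \ref{prop:Y} and \ref{prop:irr}, $S$ is a normal irreducible variety, finite over $\Aff$, and $Y\to S$ is proper with connected fibers. The subset $M$ is the preimage of an open subset of $\Aff$ and maps injectively to $\Aff$. By Zariski's main theorem, $M$ is open in $S$ and $Y\to S$ is an isomorphism over it.

The torus $T_{\rm ad}\times\Gm$ acts on all these spaces, with the second factor rotating $u$. Rotate $t$ so that the coefficients of $\vartheta$ have positive weights, and rotate $u$ much faster. Then all coordinates of $\Aff$ have positive weights. So this one-parameter subgroup contracts $S$ to a point, the \emph{vertex}. A curve lies over the vertex exactly when its main component is constant, no tree lies over a point $u\ne0$, and $\vartheta$ is a power of $t$.

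\begin{Proposition}\label{prop:glue}
Suppose that $M_a^{a'}$ and $M_{a'}^{a''}$ are nonempty. Then $M_a^{a''}$ is nonempty and
\[
\dim M_a^{a''}=\dim M_a^{a'}+\dim M_{a'}^{a''}.
\]
There is a finite morphism $S_a^{a'}\to S_a^{a''}$ that preserves the main component, and these morphisms are compatible with composition.
\end{Proposition}

\begin{proof}
We may assume that $a'\ne a''$, so that the maps in $M_{a'}^{a''}$ are nonconstant. Attach such a map, at its point $\infty$, to the point $0$ of a map in $M_a^{a'}$, after translating it by the unique suitable element of $A$. The resulting curves form a union of components of the locus in $Y_a^{a''}$ with exactly one node. This locus is a divisor, and the attached curve is taken modulo rotation. The first two claims follow.

Let $\Phi$ be the reduced fiber of $Y_{a'}^{a''}$ over the vertex. Discard the constant main component of a curve in $\Phi$, and attach the rest to the marked point of a curve in $Y_a^{a'}$. This defines $Y_a^{a'}\times\Phi\to Y_a^{a''}$. Since $\Phi$ is proper and connected, we obtain a morphism $S_a^{a'}\to S_a^{a''}$, which can be computed with any point of $\Phi$. It is equivariant for $T_{\rm ad}\times\Gm$, so it sends vertex to vertex. This implies compatibility with composition.

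Translation by $A$ or $W$ does not change $E$ away from $t=\infty$, so it does not change $\vartheta$. By the description of the curves over the vertex, only the vertex maps to the vertex. An equivariant map of cones with this property is finite.
\end{proof}

\section{Rational singularities}

\subsection{The canonical class}

There are two kinds of prime divisors $\Delta$ in $Y\smallsetminus M$. The general curve of a \emph{central} divisor has one extra component, over $u=0$. The general curve of a \emph{free} divisor has an orbit of $m$ extra components, over points $u\ne0$. In both cases let $\beta_\Delta\in Q^\vee$ be the degree of one extra component. It is nonzero by stability.

As $Y$ is smooth, we may compute divisor classes after removing the strata of codimension at least two. The universal curve $\cC$ is then the blow-up of $\PP^1\times Y$ at the attaching points over the divisors $\Delta$. Let $\cE\subset\cC$ be the union of the exceptional divisors over the free $\Delta$. The section $du/u$ gives
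\begin{equation}\label{eq:omega}
\omega_{\cC/Y}(0+\infty)\cong\cO(\cE).
\end{equation}

\begin{Proposition}\label{prop:K}
We have
\[
K_Y\sim_\QQ-\sum_{\Delta\text{ central}}\Delta+\sum_{\Delta\text{ free}}(|\beta_\Delta|-2)\Delta .
\]
\end{Proposition}

\begin{proof}
For an equivariant perfect complex $\mathcal F$ on $\cC\times\PP^1_t$, let $\Det\mathcal F$ be the class on $Y$ of the determinant of $R\Gamma(\mathcal F)^{\mu_m}$. Then $K_{Y/\fM}=\Det\fa(-\infty)$.

Let $\mathfrak n\subset\fa$ be the sheaf of sections that lie in the nilradical along $t=0$. The Killing form and the invariant form $dt/t$ identify $\fa^*\otimes\omega_{\PP^1}$ with the subsheaf of $\mathfrak n$ vanishing along $t=\infty$. This subsheaf differs from $\fa$ by trivial bundles on $\cC\times\{0\}$ and $\cC\times\{\infty\}$, and these become acyclic after twisting by $\omega_{\cC/Y}(\infty)$. So Serre duality and \eqref{eq:omega} give $-K_{Y/\fM}=\Det\fa(\cE-0)$. Hence
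\[
2K_{Y/\fM}=\Det\fa(-\infty)-\Det\fa(\cE-0)=\Det(\fa|_0)-\Det(\fa|_\infty)-\Det(\fa(\cE)|_\cE).
\]
The family $\fa|_\infty$ is equivariantly constant. So is $\fa|_0$, because $A$ commutes with $\sigma$ and changes only the formal trivialization.

Over a free divisor, $\mu_m$ permutes the $m$ extra components freely, and $\cO(\cE)$ has degree $-1$ on each of them. On one such component times $\PP^1_t$, the Euler characteristic of $\fa(\cE)$ is minus the dimension of the space of based maps of degree $\beta_\Delta$, that is, $-2|\beta_\Delta|$. Therefore
\[
K_{Y/\fM}\sim_\QQ\sum_{\Delta\text{ free}}|\beta_\Delta|\Delta .
\]
The logarithmic tangent complex of $\fM$ is the invariant part of $R\Gamma$ of the cokernel of
\[
\omega_{\cC/Y}(0+\infty)^{-1}\to\pr^*T_{\PP^1}(-0-\infty).
\]
By \eqref{eq:omega} this cokernel is $\cO_\cE$. So $K_\fM$ pulls back to $-\sum_{\rm central}\Delta-2\sum_{\rm free}\Delta$. Adding the two formulas gives the result.
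\end{proof}

\subsection{Two lemmas on the boundary}

\begin{Lemma}\label{lem:exc}
A free divisor with $|\beta_\Delta|\ge2$ is exceptional over $S$.
\end{Lemma}

\begin{proof}
Write $\beta=\beta_\Delta$. Fix the main component and the attaching points. The extra component then moves in a family of dimension $2|\beta|-2$. By Proposition \ref{prop:Y}, the image in $\Aff$ depends only on its jumping polynomial.

Suppose that this polynomial has $r$ distinct nonzero roots. At each of them the corresponding map to $\mathrm{Gr}$ is nonconstant, and so contributes at least $1$ to every $\langle\beta,\Lambda_i\rangle$. There are at least two indices $i$, so $r\le|\beta|/2$. The image of the family thus has dimension at most $|\beta|/2$, which is less than $2|\beta|-2$.
\end{proof}

\begin{Lemma}\label{lem:D}
There is an effective divisor $D\sim0$ on $Y$, supported on $Y\smallsetminus M$, that contains every central divisor and every free divisor with $|\beta_\Delta|=1$.
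\end{Lemma}

\begin{proof}
For a weight $\nu$ of $T$, the bundle $\varphi^*\cO(\nu)$ is trivial along the section $\infty$. Hence it is the pullback of a line bundle on $\PP^1$, twisted by $-\langle\beta_\Delta,\nu\rangle$ times each exceptional divisor over $\Delta$.

Take $\nu=\rho$ and restrict to the section $0$. Since $\cO(\rho)$ is trivial on $Aw_{a'}B/B$, we get
\[
\sum_{\Delta\text{ central}}|\beta_\Delta|\Delta\sim0 .
\]

Next, $\det R\Gamma(\cC,\operatorname{ad}E)$ is a line bundle on $Y\times\PP^1_t$, so its restrictions to $t=0$ and $t=\infty$ are isomorphic. At $t=\infty$ it is trivial. At $t=0$ the $B_0$-reduction filters $\operatorname{ad}E$ by trivial bundles and the bundles $L_\alpha=\varphi^*\cO(\alpha)$, where $\alpha$ runs over the roots of $G_0$. The product $\det R\Gamma(L_\alpha)\otimes\det R\Gamma(L_\alpha^{-1})$ is the Deligne pairing of $L_\alpha$ with itself. Each exceptional divisor over $\Delta$ contributes $-\langle\beta_\Delta,\alpha\rangle^2\Delta$ to this pairing. Thus
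\[
\sum_\Delta m_\Delta\Big(\sum_{\alpha>0}\langle\beta_\Delta,\alpha\rangle^2\Big)\Delta\sim0,
\]
where $m_\Delta\in\{1,m\}$ is the number of extra components. The coefficient is positive when $\beta_\Delta$ is a simple coroot. Let $D$ be the sum of the two displayed divisors.
\end{proof}

\subsection{Putting the pieces together}

\begin{Theorem}\label{thm:klt}
Let $\partial$ be the reduced divisorial part of $S\smallsetminus M$. Then $K_S+\partial\sim_\QQ0$ and $(S,\partial)$ is log canonical. There is an effective $\QQ$-divisor $\Theta$ such that $(S,\Theta)$ is Kawamata log terminal. In particular, $S$ is Cohen-Macaulay and has rational singularities.
\end{Theorem}

\begin{proof}
For a small rational number $\varepsilon\ge0$, put
\[
\Theta_\varepsilon=\sum_{\Delta\text{ central}}\Delta+\sum_{\Delta\text{ free}}(2-|\beta_\Delta|)\Delta-\varepsilon D .
\]
This divisor has normal crossings support, and $K_Y+\Theta_\varepsilon\sim_\QQ0$ by Proposition \ref{prop:K}. Its coefficients are at most $1$. By Lemma \ref{lem:D} they are less than $1$ when $\varepsilon>0$. By Lemma \ref{lem:exc}, every non-exceptional boundary divisor has coefficient $1$ at $\varepsilon=0$, and so has a positive coefficient for small $\varepsilon$.

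Passing to the coarse space of $Y$ replaces a coefficient $\theta$ by $1-(1-\theta)/r$, where $r$ is the order of the generic stabilizer. It preserves the log canonical and Kawamata log terminal conditions \cite[Proposition 5.20]{KM}. So the pushforward $\Theta_{S,\varepsilon}$ to $S$ is effective, and $\Theta_{S,0}=\partial$. A pluricanonical form that trivializes $K_Y+\Theta_\varepsilon$ also trivializes $K_S+\Theta_{S,\varepsilon}$. Hence the former is the pullback of the latter. It follows that $(S,\partial)$ is log canonical and that $(S,\Theta_{S,\varepsilon})$ is Kawamata log terminal for $\varepsilon>0$. The last assertion is \cite[Theorems 5.22 and 5.10]{KM}.
\end{proof}

\section{From double cosets to curves}

Fix $y\in\WT$ of level $k>0$ and an integer $N\ge2$.

\subsection{The change of variables}

Put $b=t^N/\pi$, and let $\bb=N\delta-\pi$ be its weight. Every root can be written uniquely as $\beta+i\bb$ with $\beta\in Q$. Define
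\[
\hN(\beta+n\pi)=\hgt\beta+hNn,\qquad\text{so that}\qquad \hN(\beta+i\bb)=\hgt\beta .
\]
On a real root, $\hN$ is never divisible by $h$. The two notions of positivity differ by the set of roots
\[
\Xi=\{\eta\mid \eta<0,\ \hN(\eta)\ge0\}.
\]

\begin{Lemma}\label{lem:Xi}
Let $z$ have positive level. For large $N$, every $\eta\in\Xi$ satisfies $z\eta>0$ and $\hN(z^{-1}\eta)<0$.
\end{Lemma}

\begin{proof}
If $\eta=\alpha+j\delta+n\pi\in\Xi$, then $n<0$ and $j\ge N|n|$. If $z$ has level $k'$, then $z^{\pm1}\eta$ has $\delta$-coefficient $j+O(1)$ and $\pi$-coefficient $n\pm k'j+O(1)$. Both claims follow.
\end{proof}

Conjugation by $y^{-1}$ replaces $t$ by $t'=t\pi^{-k}$. We will work in the rings
\[
\cA=\CC[[t',\pi]][1/t'\pi]\subset F((t)),\qquad \cA_0\subset\cA ,
\]
where $\cA_0$ consists of the series whose exponents lie in a translate of the real cone spanned by those of $t'$ and $b$. Equivalently, $\cA_0$ consists of the series in $\cA$ whose $t$-degree is bounded above when they are written in $t$ and $b$. Thus $\cA_0\subset\CC((b))((t^{-1}))$.

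\subsection{The central extensions}

Both $\bG(F)$ and $\bG^-(\CC((b)))$ give central extensions of $G_0(\cA_0)$ by $\ZZ$, by taking the valuation on the center.

\begin{Lemma}\label{lem:central}
These two extensions are isomorphic, up to an automorphism of $\ZZ$.
\end{Lemma}

\begin{proof}
For a field $L$, Matsumoto \cite{Ma} constructs an extension of $G_0(L)$ by $K_2(L)$. Its pushout along the tame symbol of a discrete valuation splits over the valuation ring, compatibly with the root subgroups. For a field of Laurent series, this pushout is the Kac-Moody extension. See \cite{Ga} and \cite[Section 12]{BD}.

Let $R$ be a complete normal local domain of dimension two with residue field $\CC$, and let $L$ be its fraction field. For a prime $\mathfrak p$ of height one, let $\partial_{\mathfrak p}:K_2(L)\to\ZZ$ be the tame symbol followed by the order of vanishing on $R/\mathfrak p$. The reciprocity law states that $\sum_{\mathfrak p}\partial_{\mathfrak p}=0$ \cite{KK}.

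Fix two primes $\mathfrak p_1,\mathfrak p_2$, and consider the elements of $G_0(L)$ that are regular at all other primes. For each other $\mathfrak p$, the splitting gives a $\ZZ$-valued homomorphism on the preimage of this group, extending $\partial_{\mathfrak p}$. A given element is a product of root elements, so it is killed by almost all of these homomorphisms. Their sum extends $-\partial_{\mathfrak p_1}-\partial_{\mathfrak p_2}$. Hence the extensions defined by $\partial_{\mathfrak p_1}$ and $-\partial_{\mathfrak p_2}$ are isomorphic on this group.

Each of $\cA$ and $\cA_0$ is obtained from a complete toric ring $R$ by removing its two boundary divisors. For $\cA$, the completed fields at these divisors are $F((t))$ and $\CC((t'))((\pi))$. For $\cA_0$ they are $\CC((b))((t^{-1}))$ and the same field $\CC((t'))((\pi))$. The lemma follows.
\end{proof}

A group generated by divisible subgroups has at most one lift to a central extension by $\ZZ$. So the isomorphism matches the lifts of root subgroups, tori, and pro-unipotent groups. On monomial matrices it induces an isomorphism
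\[
\tau:\pi^{Q^\vee}\rtimes W\to b^{Q^\vee}\rtimes W
\]
that takes the reflection in each real root to the reflection in the same root.

Define a cocharacter $\xi$ of $T_{\rm ad}$, an integer $m$, and $\sigma:\mu_m\to T_{\rm ad}$ by
\begin{equation}\label{eq:sigma}
\langle\xi,\beta\rangle=\hN(y\beta),\qquad m=\hN(y\bb)=hkN^2,\qquad \sigma(\zeta)=\xi(\zeta).
\end{equation}
Since $h$ divides $m$, no real root is trivial on $\sigma$. Lift $\xi$ to a rational coweight. If $y^{-1}z\in\pi^{Q^\vee}\rtimes W$, write $\tau(y^{-1}z)=b^{\kappa_z}w_z$, and attach to $z$ the label
\begin{equation}\label{eq:label}
(w_z,d_z),\qquad d_z=\xi-w_z^{-1}(\xi+m\kappa_z)\in Q^\vee .
\end{equation}
Distinct elements have distinct labels. We write $M_z^{z'}$, $Y_z^{z'}$, $S_z^{z'}$ for the corresponding spaces. Replacing $y$ by $z$ replaces $\xi$ by $\xi-d_z$, and changes these spaces only by translation by $w_z^{-1}$.

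\begin{Theorem}\label{thm:cosets}
Suppose that $\bw=y^{-1}x\in\pi^{Q^\vee}\rtimes W$, and that the conclusion of Lemma \ref{lem:Xi} holds for $x$ and $y$. Then there is a bijection $X_y^x\to M_y^x(\CC)$.
\end{Theorem}

The proof occupies the rest of this section. A group \emph{spanned} by a set of roots is the exponential of the product of their root spaces. Let
\begin{align*}
U_0&\text{ be spanned by the }\eta\text{ with }\hN(\bw^{-1}\eta)<0\text{ and }y\eta>0,\\
U_\infty&\text{ be spanned by the }\eta\text{ with }\hN(\eta)<0\text{ and }y\eta<0 .
\end{align*}
These are subgroups of $w_xU^-w_x^{-1}(\CC((b)))$ and $U^-(\CC((b^{-1})))$. Let $T_1$ be the kernel of $T(\CC[[b^{-1}]])\to T$. Let $\cM$ be the set of maps $f:\Spec\CC[b^{\pm1}]\to\bG^-/U$ such that
\begin{equation}\label{eq:cond}
f\in U_\infty T_1\cdot U\ \text{ at }b=\infty,\qquad
f\in U_0\,\tau(\bw)\,T(\CC[[b]])\cdot U\ \text{ at }b=0 .
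\end{equation}
Let $\cM^\flat$ be the analogous set for $G_0((t^{-1}))/U$ and $T_0$. A map in $\cM^\flat$ has a unique lift that satisfies the condition at $\infty$. So $\cM^\flat$ is the disjoint union of the sets $\cM$ attached to the elements $x\pi^{nc}$, $n\in\ZZ$.

\subsection{Factorizations}

Loop rotations in $I$ and $I_\infty$ can be moved past $x$ and $y$, so we discard them. In this subsection and the next we also work modulo the center.

We say that a loop is \emph{supported in} a submonoid $\Sigma\subset Q\oplus\ZZ\pi$ if $\chi'-\chi+j\delta+n\pi\in\Sigma$ whenever $t^j\pi^n$ occurs in an entry from weight $\chi$ to weight $\chi'$ of $V$. This condition is preserved by products, logarithms, and exponentials. Inside $G_0(\cA)$, the groups
\[
I,\qquad J=y^{-1}Iy,\qquad J^-=y^{-1}I_\infty y\cap G_0(\cA)
\]
consist of the elements supported in $\eta\ge0$, in $y\eta\ge0$, and in $y\eta\le0$, respectively. The entries of elements of $J^-$ lie in $\cA_0\cap\CC[b^{\pm1}]((t^{-1}))$. Since $J\bw I\subset G_0(\cA)$, multiplication by $y^{-1}$ identifies $\bigcup_nX_y^{x\pi^{nc}}$ with
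\[
X^\flat=(J^-\cap J\bw I)/(J^-\cap I).
\]

An element of $G_0(\cA)$ supported in $\hN\ge0$ lies in the Iwahori subgroup of $G_0(\CC((b))[[t]])$. Let $I_N$ be the group of such elements whose image in $T_0(\CC((b)))$ lies in $T_0(\CC[[b]])$. Then
\begin{equation}\label{eq:IN}
I_N\cap G_0(\cA_0)=T_0(\CC[[b]])\,U(\CC((b))).
\end{equation}
Let $U_\Xi\subset I_N$ be the group spanned by $\Xi$.

\begin{Lemma}\label{lem:fact}
\begin{enumerate}[(a)]
\item $U_0\subset J\cap G_0(\cA_0)$ and $J\bw\subset U_0\bw I_N$.
\item Every $j\in J^-$ can be written as $vg$, where $v\in U_\infty$, $g\in T_0(\CC[[b^{-1}]])\,U(\CC((b^{-1})))$, and $g$ is supported in $\eta\ge0$. In particular, $J^-\cap I_N\subset I$.
\item $I_N=U_\Xi(I_N\cap I)=(I_N\cap I)U_\Xi$. Moreover, $U_\Xi\subset\bw^{-1}J\bw$ and $\bw^{-1}J\bw\cap I\subset I_N$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) The first claim follows by inspecting supports. Filter $\bw^{-1}J\bw=x^{-1}Ix$ by the $\pi$-coefficient of $x\eta$. The top quotient is a conjugate of $\bB$, and the other layers are copies of $\mathfrak g_0((t'))$. An element of a layer is the sum of a series in the roots with $\hN<0$ and finitely many other terms. Successive approximation therefore writes any element of the group as $vg$, with $v\in\bw^{-1}U_0\bw$ and $g$ supported in $\hN\ge0$. The factor $g$ lies in $G_0(\cA)$ and is supported in $x\eta\ge0$. Since $x\bb>0$, it lies in $I_N$.

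(b) Argue in the same way with $J^-$. Its top quotient is a conjugate of $\bB_-$, in which only finitely many roots have $\hN<0$. The second factor $g$ has bounded $t$-degree, and it is supported in $\hN\ge0$ and in $y\eta\le0$. So its torus part is a series in $b^{-1}$. By Lemma \ref{lem:Xi}, no root of $\Xi$ occurs in the logarithm of its unipotent part. Hence $g$ is supported in $\eta\ge0$. If $j\in I_N$, then $v=1$.

(c) Filter $I_N$ by $\hN$, and split each layer into the roots of $\Xi$ and the positive roots. This gives the factorizations. The inclusion $U_\Xi\subset x^{-1}Ix$ is Lemma \ref{lem:Xi}. By the same lemma, a root with $\eta>0$ and $x\eta>0$ has $\hN(\eta)>0$. Applying this to the logarithm of the unipotent part of an element of $x^{-1}Ix\cap I$ gives the last inclusion.
\end{proof}

\subsection{Lifting a curve to the group}

Write $y=w_y\pi^\mu$ and $m'=kN-1$. The \emph{twist} of a loop is obtained by substituting $b=u^{m'}$ and conjugating by $u^\mu$. It replaces a root vector of weight $\eta=\beta+i\bb$ by $u^n$ times a root vector of weight $\beta$, where $n$ is the $\pi$-coefficient of $y\eta$. The twist of an element of $J^-$ lies in $G_0(\CC((t^{-1}))[u^{-1}])$. Conversely, every $\mu_{m'}$-invariant element of this group that equals $1$ at $u=\infty$ is the twist of an element of $J^-$.

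\begin{Lemma}\label{lem:lift}
Let $f:\Spec\CC[b^{\pm1}]\to G_0((t^{-1}))/U$ satisfy the condition \eqref{eq:cond} at $\infty$. Suppose that $f\in\cM^\flat$, or that $f=pU$ for a polynomial loop $p$. Then $f=jU$ for some $j\in J^-$.
\end{Lemma}

\begin{proof}
Let $\varphi$ be the twist of the image of $f$ in $\fB$. It is $\mu_{m'}$-equivariant and regular at $u=\infty$. Only finitely many roots $\eta$ of $U_\infty$ have $y\eta\in Q$, and they span a subgroup of $J^-$ whose twist is constant in $u$. After translating by this subgroup we may assume that $\varphi(\infty)=B$.

We first reduce to the case where $\varphi$ maps $\Aff^1=\Spec\CC[u^{-1}]$ into $\mathrm{Fl}$. This already holds if $f=pU$. If $f\in\cM^\flat$, then $\varphi$ is also regular at $u=0$. By \eqref{eq:poles}, the trivialization of its bundle $E$ extends to the complement of finitely many lines $t=\text{const}$.

The group $\mu_{m'}$ acts freely on $\Aff^1\times\{t\ne0,\infty\}$, and the quotient is $\Aff^1\times\Gm$. In the twisted variables its coordinates are $\pi^{-1}=t^{-N}u^{-1}$ and $t'=t^{-m'}$. Conjugation by $t^{N\mu_0}$, where $\mu_0$ is the finite part of $\mu$, removes the action on $G_0$. So $E$ descends to a $G_0$-bundle on $\Aff^1\times\Gm$, trivialized away from finitely many lines $t'=\text{const}$. Use this trivialization to extend the bundle across $t'=0$.

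Every $G_0$-bundle on $\Aff^2_\CC$ is trivial \cite{Ra}. Comparing the two trivializations gives $j_1\in G_0(\CC[t',1/q(t')][\pi^{-1}])$, with $q(0)\ne0$, such that $j_1^{-1}\varphi$ maps $\Aff^1$ into $\mathrm{Fl}$. Since $\varphi(\infty)=B$, the value of $j_1$ at $\pi^{-1}=0$ lies in $G_0(\CC[t'])$, and we may normalize it to $1$. Then $j_1$ is the twist of an element of $J^-$. This completes the reduction.

Now let $\varphi:\Aff^1\to\mathrm{Fl}$ be equivariant for a homomorphism $\sigma_0:\mu_{m'}\to T_0\times\Gm$. Let its generic point lie in the Schubert cell of $w$, and suppose that $s_iw<w$. The map lifts uniquely to $P_i\times^B\overline{Bs_iwB}/B$, where $P_i$ is the minimal parabolic subgroup. So it gives an equivariant map to $P_i/B=L_i/(L_i\cap B)$, where $L_i\supset T_0\times\Gm$ is the Levi subgroup.

Equivariant torsors over $\Aff^1$ under a connected solvable group are equivariantly trivial. Hence this map lifts to $g_1\in L_i(\CC[u^{-1}])$ with $g_1(\zeta u)=\sigma_0(\zeta)g_1(u)\sigma_1(\zeta)^{-1}$, for some $\sigma_1:\mu_{m'}\to T_0\times\Gm$. Then $g_1^{-1}\varphi$ is $\sigma_1$-equivariant and lands in a smaller Schubert variety.

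By induction, $\varphi=gB$ with $g(\zeta u)=\sigma_0(\zeta)g(u)\sigma_r(\zeta)^{-1}$ for some $\sigma_r$. As $g(\infty)\in B$, the loop $g(u)g(\infty)^{-1}$ is an invariant lift of $\varphi$ that equals $1$ at $\infty$. It has no loop rotation component, so it is the twist of some $j\in J^-$. Finally, $f$ and $jU$ differ by an element of $T_0(\CC[b^{\pm1}])$. By Lemma \ref{lem:fact}(b) this element is constant, and we absorb it into $j$.
\end{proof}

\begin{Lemma}\label{lem:I}
We have $I=(I\cap J^-)(I\cap I_N)$.
\end{Lemma}

\begin{proof}
By the Iwahori factorization, an element of $I$ is the product of an element $p_0\in G_0(\cO[t^{-1}])$ with $p_0\equiv1\bmod\pi$ and an element of $\bB(\cO)\subset I\cap I_N$. The ring $F[t^{\pm1}]$ is Euclidean, so $p_0$ is a product of root elements over it. Truncate their coefficients at a high power of $\pi$. The resulting polynomial loop $p$ is close to $p_0$, and its $t$-degrees are bounded independently of the truncation. So we may assume that $p\equiv1\bmod\pi$ and $p^{-1}p_0\in I\cap I_N$.

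In the variables $t,b$ we have $p\equiv1\bmod b^{-1}$. Hence $pU\in vT_1\cdot U$ at $\infty$, for some $v\in U^-(b^{-1}\CC[[b^{-1}]])$. The roots occurring in $v$ lie in $-\Xi$, so $v\in U_\infty$ by Lemma \ref{lem:Xi}. By Lemma \ref{lem:lift}, $pU=jU$ with $j\in J^-$. The first factor of $j$ in Lemma \ref{lem:fact}(b) is then $v$. Both factors are supported in $\eta\ge0$, so $j\in I$. Therefore $j^{-1}p\in I\cap U(\CC[b^{\pm1}])\subset I\cap I_N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cosets}}

\subsubsection{A bijection $X^\flat\to\cM^\flat$}

Put $\cX=J^-\cap J\bw I_N$. By Lemma \ref{lem:fact}(b) and (c), there is a natural map $\cX/(J^-\cap I_N)\to X^\flat$. It is surjective by Lemma \ref{lem:I}. To see that it is injective, write two elements of $\cX$ as $j_r=i_r\bw g_r$ with $i_r\in J$ and $g_r\in I_N\cap I$, for $r=1,2$. If $j_1^{-1}j_2\in I$, then $\bw^{-1}i_1^{-1}i_2\bw$ lies in $I$, and hence in $I_N$. So $j_1^{-1}j_2\in I_N$.

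For $j\in\cX$, consider the map $jU$, rescaled by the element of $T_0(\CC)$ that normalizes it at $\infty$. It lies in $\cM^\flat$ by Lemma \ref{lem:fact}(a), (b) and \eqref{eq:IN}. Since $J^-\cap I_N=J^-\cap T_0(\CC)U(\CC[b^{\pm1}])$, this defines an injection $\cX/(J^-\cap I_N)\to\cM^\flat$. It is surjective by Lemma \ref{lem:lift}, the inclusion $U_0\subset J$, and \eqref{eq:IN}.

\subsubsection{The central coordinate}

We show that this bijection takes $X_y^x$ to $\cM$. Let $L(\Lambda_0)$ be the integrable module with highest weight vector $v_0$. The sets $X_y^{x\pi^{nc}}$ are disjoint, because the maximal pole order of $g^{-1}$ on $L(\Lambda_0)\otimes\cO$ is constant on each double coset and separates the values of $n$. So it suffices to show that an element $j\in\cX$ whose image lies in $\cM$ defines a point of $X_y^x$.

Let $\tilde j\in\bG^-(\CC[b^{\pm1}])$ be the lift for which $\tilde jU$ satisfies the condition at $\infty$ up to a constant. After twisting, this is the lift that is regular at $u=\infty$. So $j\mapsto\tilde j$ splits the extension by $\ZZ$ over $J^-$. The group $J^-$ is generated by divisible subgroups, since its top quotient is, and since $\CC((t'))[\pi^{-1}]$ is Euclidean. Under Lemma \ref{lem:central}, therefore, $\tilde j$ is the lift that lies in $y^{-1}I_\infty y$.

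The condition at $0$ now reads $\tilde j=\tilde v\bw\tilde g$, with $v\in U_0\subset J$. Here $\tilde g$ is a product of canonical lifts of elements of $T_0(\CC[[b]])$ and of positive root subgroups over $\CC((b))$. Filter $L(\Lambda_0)\otimes F$ by $\hN$. These torus elements preserve the filtration and the line $\CC v_0$, and the root elements act trivially on the associated graded space. So the coefficient of $v_0$ in $\tilde g^{-1}v_0$ lies in $\cO^\times$.

On the other hand, Lemma \ref{lem:fact}(c) gives $\tilde g^{-1}\in\pi^{nc}IU_\Xi$ for some $n$, and $U_\Xi$ fixes $v_0$. So this coefficient lies in $\pi^n\cO^\times$, and $n=0$. Thus $\tilde g\in U_\Xi I$. It follows that $\tilde j\in J\bw I$ holds in $\bG(F)$, as required.

\subsubsection{A bijection $\cM\to M_y^x(\CC)$}

Define $U_0'$ and $U_\infty'$ like $U_0$ and $U_\infty$, but with $\hN(y\eta)\ge0$ in place of $y\eta>0$, and $\hN(y\eta)<0$ in place of $y\eta<0$. Let $U_*$ be spanned by $y^{-1}\Xi$. By the second inequality of Lemma \ref{lem:Xi}, for $x$ and for $y$, there are unique factorizations
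\[
U_0'=U_*\cdot U_0,\qquad U_\infty=U_*\cdot U_\infty' .
\]
Only finitely many roots of $y^{-1}\Xi$ have a given value of $\hN$, so $U_*\subset U^-(\CC[b^{\pm1}])$. Hence $U_*$ acts on the set of maps that satisfy \eqref{eq:cond} for the pair $(U_0',U_\infty)$. Each orbit contains exactly one element of $\cM$, and exactly one map that satisfies \eqref{eq:cond} for $(U_0',U_\infty')$.

For a map $f$ of the second kind, put
\begin{equation}\label{eq:phi}
\varphi(u)=u^\xi\cdot f(u^m).
\end{equation}
This operation attaches the power $u^{\hN(y\eta)}$ to the root $\eta$, and it turns $\tau(\bw)$ into $w_xu^{-d_x}$. So the image of $\varphi$ in $\fB$ is equivariant, extends to $\PP^1$, and satisfies $\varphi(\infty)=B$ and $\varphi(0)\in Aw_xB/B$. Moreover, $\varphi u^{d_x}$ is regular at $0$ as a map to $\bG^-/U$ and is asymptotic to $u^{d_x}$ at $\infty$. So the degree is $d_x$.

Conversely, a point of $M_y^x$ has a unique lift to $\bG^-/U$ over $\Gm$ with these asymptotics. This lift is equivariant by uniqueness, so it has the form \eqref{eq:phi}. This proves Theorem \ref{thm:cosets}. \qed

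\section{The dimension formula and proof of Theorem \ref{thm:main}}

\subsection{The tangent space at an invariant curve}

\begin{Proposition}\label{prop:dim}
Let $z\le z'$ have positive level. For large $N$, the space $M_z^{z'}$ is nonempty and has dimension $\ell(z')-\ell(z)$.
\end{Proposition}

\begin{proof}
By Proposition \ref{prop:glue} we may assume that $z'=zs_\gamma$, with $\gamma>0$ and $z\gamma>0$. We may also take $y=z$. For large $N$ we have $\hN(\gamma)>0$ and $\hN(z\gamma)>0$. Write $\gamma=\beta+i\bb$, and let $x_{\pm\gamma}$ be the root subgroups. The identity
\[
x_{-\gamma}(1)=x_\gamma(1)\,\dot s_\gamma\,x_\gamma(1)
\]
shows that $f=x_{-\gamma}(1)U$ satisfies \eqref{eq:cond} for $(U_0',U_\infty')$. So \eqref{eq:phi} gives a point $\varphi\in M_z^{z'}$. As this space is smooth and irreducible, its dimension is that of $H^0(\PP^1,\varphi^*T_\fB(-\infty))^{\mu_m}$.

The curve $\varphi$ lies in an orbit of the subgroup $SL_2$ attached to $\beta$. So $\varphi^*T_\fB$ is a product of bundles of finite rank, one for each $\beta$-string of affine roots. Each of these is globally generated. Hence, after twisting by $-\infty$, its $h^0$ equals its Euler characteristic. Each is also filtered by line bundles, indexed by the negative affine roots in the string, with multiplicity.

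On the locus $u\ne0,\infty$, the invariant sections of these line bundles have a basis indexed by the roots $-\eta$ with $\hN(\eta)>0$. By the identity above, the section $-\eta$ vanishes at $\infty$ if and only if $\hN(z\eta)>0$. It is regular at $0$ if and only if $\hN(zs_\gamma\eta)\le0$. Write $[\,\cdot\,]$ for the indicator of a condition. A string then contributes the finite sum
\[
\sum_{\eta}\big([\hN(z\eta)>0]-[\hN(zs_\gamma\eta)>0]\big),
\]
taken over the roots $\eta$ with $\hN(\eta)>0$ that lie in the negative of the string modulo $\ZZ\bb$.

The terms with $\hN(s_\gamma\eta)>0$ cancel under $\eta\mapsto s_\gamma\eta$. For any other term, $\eta$ is real. Put $\eta'=-s_\gamma\eta$. The term equals $[\hN(z\eta)>0]+[\hN(z\eta')>0]-1$. Since $\eta+\eta'$ is a positive multiple of $\gamma$, at least one of the two indicators is $1$. Therefore
\begin{equation}\label{eq:count}
\dim M_z^{z'}=\#\{\eta\mid \hN\text{ is positive on }\eta,\ \eta',\ z\eta,\ z\eta'\}.
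\end{equation}

For a root $\eta=\alpha+j\delta+n\pi$ in this set, $\eta+\eta'$ is $\gamma$, $2\gamma$, or $3\gamma$. Hence $0<\hN(\eta)<3\hN(\gamma)$ and $0<\hN(z\eta)<3\hN(z\gamma)$. Dividing by $hN$, we see that $n+j/N$ and $n+kj+j/N$ are bounded independently of $N$. So $\eta$ lies in a fixed finite set. For large $N$, positivity of $\hN$ agrees with lexicographic positivity on any given finite set of real roots. The set in \eqref{eq:count} is then $\Inv^{++}_z(s_\gamma)$, and \eqref{eq:MO} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

By Theorem \ref{thm:cosets} and Proposition \ref{prop:dim}, $Z$ contains $[y,x]$. Let $z\in Z$, and take $N$ large for $y,z,x$. Then $M_y^z$ is nonempty, and Propositions \ref{prop:glue} and \ref{prop:dim} give
\[
\dim M_y^z=\dim M_y^x-\dim M_z^x=\ell(z)-\ell(y).
\]
In particular, $\ell(z)\ge\ell(y)$. So $z$ is reached from $x$ by descending through at most $\ell(x)-\ell(y)$ covers. There are finitely many choices at each step, so $Z$ is finite. We may thus take $N$ large enough for all elements of $Z$ and all comparable pairs in $Z$ at once.

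Parts (1), (2), and (4) now follow from Section 3 and Theorem \ref{thm:cosets}. Parts (5) and (6) are Theorem \ref{thm:klt}.

The morphisms in (3) are those of Proposition \ref{prop:glue}. They preserve the main component, and the main component of a point of $M_y^z$ determines both $z$ and the point. So $\bigsqcup_zM_y^z\to S_y^x$ is injective. Within $S_y^z$, the subset $M_y^z$ is the locus where the main component has degree $d_z$. It is therefore the full preimage of its image. Since $S_y^z\to S_y^x$ is a closed map, this image is locally closed. \qed

\section{Further questions}

\subsection{The auxiliary integer}

The integer $N$ enters when the lexicographic order on roots is replaced by the linear function $\hN$. Theorem \ref{thm:cosets} shows that this does not affect the points of the slice, but it may affect the boundary that we add.

\begin{Question}
Is there a limit of the cones $S_y^x$ that is independent of $N$ and still has rational singularities? Are the finite maps $S_y^z\to S_y^x$ closed embeddings?
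\end{Question}

\subsection{Other Kac-Moody groups}

Our change of variables uses the loop realization of $\bG$, although the statement of Theorem \ref{thm:main}(5) makes no reference to it.

\begin{Question}
Do the transverse slices for a Kac-Moody group of indefinite type lie in affine cones of dimension $\ell(x)-\ell(y)$ with rational singularities?
\end{Question}

\end{document}
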